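# Solving $k$-SUM and point location with an optimal number of linear queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a point can be located in any arrangement of $m$ hyperplanes in $\mathbb R^n$ by a deterministic linear decision tree of depth $O(n\log m)$. It follows that the linear decision tree complexity of $k$-SUM is $\Theta(nk\log(n/k))$ for all $2\le k\le n/2$, and that of subset-sum is $\Theta(n^2)$. For constant $k$ this improves the $O(n^3\log^3 n)$ bound of Cardinal, Iacono and Ooms, and the later $O(n\log^2 n)$ bound of Kane, Lovett and Moran, to the optimal $O(n\log n)$. Queries on $2k$ input numbers suffice in this case.

We also prove a lower bound for small arrangements that exceeds the information-theoretic one. The worst-case complexity of point location is therefore $\Theta(\min\{m,n\log m\})$ for all $n\ge1$ and $m\ge 2$.

## 1 Introduction

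An instance of $k$-SUM is a list of $n$ real numbers, and the question is whether some $k$ of them add up to zero. Geometrically, the list is a point of $\mathbb R^n$, and we ask whether it lies on one of at most $n^k$ fixed hyperplanes.

Cardinal, Iacono and Ooms [CIO16] used this view to solve the problem, for constant $k$, with $O(n^3\log^3 n)$ linear queries. The best bound we know of is $O(n\log^2 n)$ [KLM19], against a lower bound of $\Omega(n\log n)$. Behind this gap lies an older question, discussed in [HKLM20]. An arrangement of $m$ hyperplanes has $m^{O(n)}$ cells. Can the cell containing a point always be found with $O(n\log m)$ linear queries?

### 1.1 Our results

In Section 3 we answer this question positively. The trees are deterministic, the coefficients of the hyperplanes are arbitrary reals, and no general position is assumed.

In Section 4 we give matching lower bounds. For $k$-SUM it is enough to count cells. For general arrangements it is not: $n\log n$ hyperplanes form only $2^{O(n\log\log n)}$ cells, yet they can require $\Omega(n\log n)$ queries.

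In Section 5 we turn to the size of the queries. A separate and shorter argument gives depth $O(n\log n)$ for constant $k$ with queries of size $2k$. Table 1 collects the bounds.

| Problem | Query size | Previous bound | New bound | Theorem |
|---|---|---|---|---|
| $k$-SUM, constant $k\ge 2$ | $2k$ | $O(n\log^2n)$ [KLM19] | $\Theta(n\log n)$ | 11, 14 |
| $k$-SUM, $2\le k\le n/2$ | $n$ | $O(nk\log^2n)$ [KLM19] | $\Theta(nk\log\frac nk)$ | 11 |
| Subset-sum | $n$ | $O(n^2\log n)$ [KLM19] | $\Theta(n^2)$ | 11 |
| Point location | $n$ | $O(n\log^2n\log m)+n^{1+o(1)}$, expected [HKLM20] | $\Theta(\min\{m,n\log m\})$ | 1, 12 |

*Table 1. Depths of linear decision trees.*

These results concern depth only. The main theorem of [CIO16] also bounds the time spent choosing the queries. Our trees are nonuniform, and we claim no such time bound.

## 2 Definitions and previous work

### 2.1 Definitions

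**Problem ($k$-SUM).** Given $q\in\mathbb R^n$, decide whether $q_{i_1}+\dots+q_{i_k}=0$ for some indices $i_1,\dots,i_k$.

Our results hold whether or not the indices must be distinct. In linear degeneracy testing ($k$-LDT) the equation is $c+\sum_j\alpha_jq_{i_j}=0$, for fixed reals $c,\alpha_1,\dots,\alpha_k$. In subset-sum, any nonempty set of indices is allowed.

**Problem (point location).** Fix $m\geq2$ hyperplanes in $\mathbb R^n$. Given $q\in\mathbb R^n$, determine for each hyperplane whether $q$ lies above, below or on it.

A *linear query* asks whether an affine function of $q$ is at most $0$. Its *size* is the number of coordinates involved. A *linear decision tree* accesses $q$ only through such queries, and it is *$s$-linear* if they have size at most $s$.

We write $\log$ for the binary logarithm. We often use the fact that $M$ linear forms on $\mathbb R^d$ have at most $(2eM)^d$ sign vectors [KLM19, Section 2].

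### 2.2 Previous results

Erickson [E99] proved that $k$-linear trees for $k$-SUM need depth $\Omega(n^{\lceil k/2\rceil})$. Dobkin and Lipton [DL78] proved an $\Omega(n^2)$ bound for knapsack with unrestricted queries.

Trees of polynomial depth were found by Meyer auf der Heide [M84] for knapsack, and by Meiser [M93] for point location. Meiser's method was refined in [CIO16] and by Ezra and Sharir [ES19], whose bound is nearly quadratic in $n$. Kane, Lovett and Moran [KLM19] obtained the bounds in Table 1 by sorting a sample of the sums and inferring the signs of many others.

For arbitrary arrangements, Hopkins, Kane, Lovett and Mahajan [HKLM20] gave randomized trees of depth $O(n\log^2n\log m)$ with bounded error. Their zero-error trees need an additional $n2^{O(\sqrt{\log n\log\log n})}$ queries in expectation. The recent advances [AV26, CIMY26] on 3SUM and $k$-SUM concern running time rather than depth.

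We borrow several ideas.

- Charging a query to the decrease in the number of possible inputs is due to Fredman [F76]. Chan and Zheng [CZ22] made it a general amortization method.
- Estimating ratios of linear forms, and testing many small values through one linear combination, appear in [HKLM20].
- Our spanners are a variant of barycentric spanners [AK08].
- Lemma 6 adapts the exponential decay argument of [CF90, AMS98].
- Lemma 13 follows the pattern of Gluskin's argument for random polytopes [G81].

## 3 Query complexity

This section proves the main result.

**Theorem 1.** *For any $m\ge2$ hyperplanes in $\mathbb R^n$, there is a deterministic linear decision tree of depth $O(n\log m)$ solving point location. The implied constant is absolute.*

The $k$-SUM arrangement has at most $\binom{n+k-1}{k}\le(2en/k)^k$ hyperplanes. Those of $k$-LDT and subset-sum have at most $n^k$ and $2^n$.

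**Corollary 2.** *There are linear decision trees of depth $O(nk\log(n/k))$ for $k$-SUM with $2\le k\le n/2$, of depth $O(nk\log n)$ for $k$-LDT, and of depth $O(n^2)$ for subset-sum.*

### 3.1 Algorithm outline

Append a coordinate $1$ to $q$ and project onto the span of the normal vectors. We then have a set $H$ of $m$ nonzero vectors spanning $\mathbb R^d$, with $d\le\min\{m,n+1\}$. For each $h\in H$ we must find the sign of $\langle h,q\rangle$, which we call the sign of $h$. We assume throughout that $m$ exceeds a large absolute constant, since otherwise we can query every vector.

**Lemma 3.** *Suppose a tree finds the signs for every input outside a finite union of linear hyperplanes. Then a tree of twice the depth, with the same queries up to sign, finds them for every input.*

*Proof.* Choose $p$ outside that union and orthogonal to no vector of $H$ and no nonzero query vector. Run the tree on $q+\delta p$ and on $q-\delta p$ for infinitesimal $\delta>0$. A query with vector $v$ is simulated by asking either $\langle v,q\rangle\le0$ or $\langle -v,q\rangle\le0$. The two runs disagree on $h$ exactly when $\langle h,q\rangle=0$. Otherwise both give its sign. ∎

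So we assume that $q$ lies in $X=\{x:\langle h,x\rangle\ne0\text{ for all }h\in H\}$. The following quantities depend on a point $x\in X$, which we usually omit from the notation. Put
$$z_h=|\langle h,x\rangle|,\qquad u_h=h/z_h .$$
For a basis $B\subseteq H$, let $\|y\|_B$ be the $\ell_1$ norm of the coordinates of $y$ in the basis $(u_b)_{b\in B}$. We call $B$ a *$\gamma$-spanner* of $R\subseteq H$ at $x$ if $B\subseteq R$ and $\|u_h\|_B\le\gamma$ for all $h\in R$. By Cramer's rule, a basis in $R$ maximizing $|\det(u_b)_{b\in B}|$ is a $d$-spanner of $R$.

For $h\notin B$, write $h=\sum_{b\in B}c_{hb}b$ and $N_h=\sum_b|c_{hb}|z_b$. The *relation* $(h,B)$ at $x$ is the vector $\theta\in\mathbb R^H$ with
$$\theta_b=c_{hb}z_b/N_h\quad(b\in B),\qquad \theta_h=-z_h/N_h,$$
and zeros elsewhere. It satisfies $\sum_a\theta_au_a=0$. Its *shares* are the numbers $\sigma_{ha}=|\theta_a|$. Thus
$$\sum_{b\in B}\sigma_{hb}=1,\qquad \sigma_{hh}=1/\|u_h\|_B\le1 .$$

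The algorithm maintains a basis $B$ with known signs. If $\sigma_{hh}$ is not small, approximate values of the shares $\sigma_{hb}$ determine the sign of $h$. We handle such vectors in large batches. The other vectors are inserted into the basis one at a time, in an order that makes $O(d\log m)$ insertions suffice.

The difficulty is to spend only $O(1)$ amortized queries per batch or insertion. For this we partition $X$ into $m^{O(d)}$ *types*, so that the type of $q$ predicts the shares of every relation the algorithm can meet. Any further queries will be paid for by eliminating a constant fraction of the types.

### 3.2 Choosing an order and the types

Set $\Gamma=2^{m^2}$. Two points *$(\varepsilon,\eta)$-agree* on a relation if each of its shares either is at most $\varepsilon$ at both points, or has values at the two points within a factor $e^\eta$.

A *derivation* of a spanning set $R$ at $x$ is an ordering of $R$ that begins with a basis, together with a relation $(h,B_h)$ for each later element $h$. The basis $B_h$ must consist of predecessors of $h$. In addition, at $x$, either $B_h$ is a $\Gamma$-spanner of the set of all predecessors of $h$, or $\|u_h\|_{B_h}\le\Gamma$.

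Agreement on a derivation extends to other relations. The next lemma loses an exponential factor in $\varepsilon$, but only a polynomial one in $\eta$. It is proved in Appendix A.

**Lemma 4.** *Let $m^{-10}\le\eta\le m^{-2}$ and $0<\varepsilon\le2^{-2m^3}$. Suppose that $x$ and $x'$ $(\varepsilon,\eta)$-agree on all relations of a derivation of $R$ at $x$. If $h\in R$ and $B$ is a $\Gamma$-spanner of $R\setminus\{h\}$ at $x'$, then $x$ and $x'$ $(2^{2m^3}\varepsilon,3m\eta)$-agree on $(h,B)$.*

Describing one basis takes $O(d\log m)$ bits. We now show that the same number of bits describes spanners for polynomially many sets at once.

**Lemma 5.** *One can assign to every spanning $R\subseteq H$ and every $x\in X$ a $d^2$-spanner $\beta(R,x)$ of $R$ at $x$, so that:*

1. *if $\beta(R,x)\subseteq R'\subseteq R$, then $\beta(R',x)=\beta(R,x)$;*
2. *for any spanning sets $S_1,\dots,S_T$ with $T\le m^2$, the tuple $(\beta(S_t,x))_{t\le T}$ takes $m^{O(d)}$ values as $x$ ranges over $X$.*

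*Proof.* All ties below are broken by fixed orders. Let $A\subseteq H$ be a basis maximizing $|\det(u_a)_{a\in A}|$, and write $h=\sum_{a\in A}c_{ha}a$. Let $j(h)\in A$ maximize $|c_{ha}|z_a$, and call the maximum $\tilde z_h$. Cramer's rule and the triangle inequality give $z_h/d\le\tilde z_h\le z_h$. Given $A$, the map $j$ is determined by the signs of at most $md^2$ linear forms in $(z_a)_{a\in A}$. So the pair $(A,j)$ takes $m^{O(d)}$ values.

Let $\beta(R,x)$ be the basis $B\subseteq R$ maximizing $|\det B|/\prod_{b\in B}\tilde z_b$. Property 1 is immediate. For $h\in R$, the coordinates of $h/\tilde z_h$ in the basis $(b/\tilde z_b)_{b\in B}$ are at most $1$ in absolute value. Hence $B$ is a $d^2$-spanner.

For property 2, fix $(A,j)$. The logarithm of the objective is
$$\kappa(B)-\langle v(B),y\rangle ,$$
where $y=(\ln z_a)_{a\in A}$, $v(B)_a=|\{b\in B:j(b)=a\}|$, and $\kappa(B)$ does not depend on $x$. Suppose two points give tuples $(B_t)$ and $(B'_t)$ with $\sum_tv(B_t)=\sum_tv(B'_t)$. Summing the optimality inequalities at the first point gives $\sum_t\kappa(B_t)\ge\sum_t\kappa(B'_t)$. The second point gives the reverse. So all these inequalities are equalities, and $B_t$ and $B_t'$ are both optimal at both points. The tie-breaking rule forces $B_t=B'_t$.

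The tuple is thus determined by $(A,j)$ and the vector $\sum_tv(B_t)$, which takes at most $(dT+1)^d$ values. ∎

The next lemma, proved in Appendix B, supplies the order of insertion. One order works for all inputs.

**Lemma 6.** *There are $L=O(\log m)$ and levels $\lambda:H\to\{0,\dots,L\}$ with the following properties. Put $R_i=\{h:\lambda(h)\le i\}$ and*
$$V_i(x)=\{h\in H:\|u_h\|_{\beta(R_i,x)}>d^2\},\qquad \nu_i(x)=\sum_{h\in V_i(x)}4^{\,i+1-\lambda(h)} .$$
*Then $R_0$ is a basis, and $\sum_{i<L}\nu_i(x)=O(d\log m)$ for every $x\in X$.*

Order $H$ by level, breaking ties arbitrarily. For $t\ge d$, let $P_t$ be the set of the first $t$ vectors.

**Lemma 7.** *The set $X$ can be partitioned into $m^{O(d)}$ types with the following property. If $x$ and $x'$ have the same type, $B$ is a $\Gamma$-spanner of $P_t$ at $x'$, and $h\notin P_t$, then $x$ and $x'$ $(2^{-m^5},3m^{-9})$-agree on $(h,B)$.*

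*Proof.* There are at most $m^2$ sets of the form $R=P_t\cup\{h\}$. The type of $x$ records:

- the signs of $H$ at $x$;
- the bases $\beta(R,x)$ of all these sets;
- for each such $R$ and each $a\in R\setminus\beta(R,x)$, how every share of $(a,\beta(R,x))$ compares with $e^{-j/m^{10}}$, for $j=0,\dots,m^{16}$.

The first two items take $m^{O(d)}$ values, by Lemma 5. Once they are fixed, the third is a sign vector of $m^{O(1)}$ linear forms in $x$. This bounds the number of types.

The relations $(a,\beta(R,x))$ form a derivation of $R$ at $x$, and points of the same type $(2^{-m^6},m^{-10})$-agree on them. Now apply Lemma 4. ∎

### 3.3 Resolving relations

At any moment, let $K\subseteq X$ be the set of points consistent with the answers so far. A statement is *known* if it holds throughout $K$. Once the sign of $b$ is known, $z_b$ is a linear form on $K$.

A type is *live* if it meets $K$. We choose a representative in $K$ for each live type, and choose again as $K$ shrinks. In this subsection, $\Pr$ denotes a fraction of the representatives. The algorithm uses no randomness.

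A *win* is a step of at most two queries that eliminates at least $1/6$ of the live types. The type of $q$ is always live, so there are $O(d\log m)$ wins in total.

**Lemma 8.** *Let $f$ be a ratio of two linear forms that are positive on $K$. Suppose that, within $K$, it varies by a factor at most $e^{m^{-8}}$ on each type. With two queries apart from wins, we can ensure that $f$ varies by a factor at most $e^{2m^{-8}}$ on all of $K$.*

*Proof.* Let $\mu$ be a median of $f$ over the representatives. Test whether $\mu e^{-m^{-8}}\le f(q)\le\mu e^{m^{-8}}$. If not, at least half the live types are eliminated, and we repeat. ∎

We call this *measuring* $f$. The next lemma verifies many upper bounds with one query.

**Lemma 9.** *Let $\tau>0$. Let $f_1,\dots,f_s$ be nonnegative on $K$, each a linear form divided by one common positive linear form. Suppose that for every $j$:*

- *$\Pr[f_j\le\tau]\ge2/3$;*
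- *if $x,x'\in K$ have the same type and $f_j(x)\le20^{s+1}\tau$, then $f_j(x')\le\max\{2f_j(x),\tau/s\}$.*

*Then there is one query that either is a win or makes it known that $\sum_jf_j\le20^{s+1}\tau$.*

*Proof.* Put $S_j=f_1+\dots+f_j$, $S_0=0$ and $\tau_j=20^j\tau$. If $x,x'\in K$ have the same type and $\tau\le T\le\tau_{s+1}$, then $S_j(x)\le T$ implies $S_j(x')\le3T$.

If $\Pr[S_s\le\tau_s]\ge2/3$, ask whether $S_s\le3\tau_s$. A positive answer gives the bound, and a negative answer is a win.

Otherwise take the least $j$ with $\Pr[S_j\le\tau_j]<2/3$. Then $\Pr[S_j>20\tau_{j-1}]>1/3$. By minimality and the first hypothesis, $\Pr[S_j\le2\tau_{j-1}]\ge1/3$. Ask whether $S_j\le6\tau_{j-1}$. A positive answer eliminates the first group of types, and a negative answer eliminates the second. ∎

When we measure a ratio $z_a/z_b$ of two basis elements, we record a *link* between $a$ and $b$. Links are kept forever, and their connected components in $H$ are the *clusters*. For $a$ and $b$ in one cluster, $z_a/z_b$ varies on $K$ by a factor at most $e^{2m^{-7}}$.

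Set $\varepsilon_0=2^{-m^4}$. A vector $h$ is *resolved* over $B$ if there is a cluster $C$ such that $\sigma_{hb}\le\varepsilon_0$ is known for all $b\in B\setminus C$.

**Lemma 10.** *Suppose that the signs of $B$ are known, and that $B$ is known to be a $\Gamma$-spanner of $P_t$. Let $G\subseteq H\setminus P_t$ be a nonempty set with positive weights. With $O(1)$ queries apart from wins, we can achieve one of the following:*

- *(a) a win;*
- *(b) a link between two elements of $B$ from different clusters;*
- *(c) at least a $1/d$ fraction of the weight of $G$ is resolved over $B$.*

*Proof.* Lemma 7 applies to every relation $(h,B)$ with $h\in G$. We go through three stages and stop as soon as an outcome is reached.

*Guessing a large share.* Fix $h\in G$ and order $B$. Let $F_j$ be the sum of the first $j$ shares $\sigma_{hb}$, so that $F_0=0$ and $F_d=1$. Within $K$, each $F_j$ varies by less than $1/(4d)$ on a type. Let $a_j$ be least with $\Pr[F_j\le a_j]\ge1/6$, and $b_j$ greatest with $\Pr[F_j\ge b_j]\ge1/6$.

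If $b_j-a_j>1/(2d)$ for some $j$, comparing $F_j$ with $(a_j+b_j)/2$ is a win. Otherwise $\sum_{j=1}^d(a_j-b_{j-1})\ge1/2$, so some term of this sum is at least $1/(2d)$. The corresponding element $\ell(h)\in B$ satisfies
$$\Pr[\sigma_{h\ell(h)}\ge1/(2d)]\ge2/3 .$$
If no $h\in G$ offers a win, we have made no query. Choose $\ell\in B$ so that $G'=\{h\in G:\ell(h)=\ell\}$ has at least $1/d$ of the weight of $G$.

*Verifying that this share is not tiny.* Apply Lemma 9 with $\tau=2d$ to the functions $1/\sigma_{h\ell}$, $h\in G'$. Their common denominator is $z_\ell$. The second hypothesis follows from Lemma 7, because $20^{m+1}\cdot2d\le\Gamma<2^{m^5}$. Unless we win, it becomes known that $\sigma_{h\ell}\ge1/\Gamma$ for all $h\in G'$.

*Verifying that the other clusters are negligible.* For $h\in G'$ and $b\in B$ outside the cluster of $\ell$, put
$$f_{hb}=\frac{\sigma_{hb}}{\sigma_{h\ell}}=\frac{|c_{hb}|z_b}{|c_{h\ell}|z_\ell}.$$
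There are $s\le m^2$ such functions. If $s=0$, then (c) holds. Otherwise let $\tau=\varepsilon_0^2$. By Lemma 7, the values of $f_{hb}$ at two points of $K$ of the same type are within a factor $e^{6m^{-9}}$, or are both at most $\Gamma2^{-m^5}<\tau/(2s)$. In particular, the second hypothesis of Lemma 9 holds.

If $\Pr[f_{hb}\le\tau]\ge2/3$ for all pairs, apply Lemma 9. Either we win, or we learn that $\sigma_{hb}\le f_{hb}\le20^{m^2+1}\tau\le\varepsilon_0$ for all pairs, which gives (c).

Otherwise some pair has $\Pr[f_{hb}>\tau]>1/3$. Ask whether $f_{hb}\le\tau/2$. A positive answer is a win. After a negative answer, $f_{hb}$ varies within $K$ by a factor at most $e^{6m^{-9}}\le e^{m^{-8}}$ on each type. We measure it, which links $b$ and $\ell$. ∎

Suppose $h$ is resolved over $B$, with cluster $C$. The shares of $B\cap C$ have sum between $1-d\varepsilon_0$ and $1$, and their ratios vary on $K$ by a factor at most $e^{2m^{-7}}$. Therefore
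$$\text{for each }b\in B\cap C,\quad \sigma_{hb}\text{ varies on }K\text{ by a factor at most }e^{3m^{-7}}.\tag{1}$$
Since $\langle h,x\rangle/N_h=\sum_{b\in B}\pm\sigma_{hb}$ with known signs, it follows that
$$\langle h,x\rangle/N_h\text{ varies on }K\text{ by at most }4m^{-7}.\tag{2}$$

### 3.4 Assembling the pieces

Give each vector $h$ the weight $4^{-\lambda(h)}$. The algorithm marks vectors as *settled*, and the sign of every settled vector will be known.

**Algorithm 1 (Point location).**

**Input:** $q\in X$. **Output:** the signs of $H$.

**0.** Set $B=R_0$. Query the signs of its elements and settle them. Then run steps 1–3 for each round $i=0,\dots,L-1$.

**1.** *(Prune.)* Let $G$ be the set of unsettled vectors. While its weight exceeds $d4^{-i-1}$, apply Lemma 10 and remove the resolved vectors from $G$. Settle a removed vector $h$ if $\sigma_{hh}\ge1/(2m^3)$ at some point of $K$.

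**2.** *(Insert.)* For each unsettled $h\in R_{i+1}$, in order:

- Apply Lemma 10 to $\{h\}$ until $h$ is resolved.
- Query the sign of $h$. Ask whether $\sigma_{hh}\le\varepsilon_0$, and measure $\sigma_{hh}$ if not. Settle $h$.
- Choose $b\in B$ with the largest share $\sigma_{hb}$ at some point of $K$. Replace $b$ by $h$ in $B$.

**3.** *(Renew.)* Choose any $x'\in K$, and let $B$ be a $d$-spanner of $R_{i+1}$ at $x'$.

*Proof of Theorem 1.* For a settled $h\notin R_0$, let $B_h$ be the basis at the moment $h$ is settled. We show by induction that the following hold at the start of round $i$.

- **(I)** All of $R_i$ is settled, the signs of all settled vectors are known, and $B$ is known to be a $2d$-spanner of $R_i$.
- **(II)** For each settled $h\notin R_0$, any two points of $K$ $(\varepsilon_0,m^{-2})$-agree on $(h,B_h)$, and $B_h$ consists of predecessors of $h$. If $h$ was settled in step 1, then $B_h\subseteq R_i$ and $\|u_h\|_{B_h}\le4m^3$ is known. If $h$ was settled in step 2, then $B_h$ is known to be a $\Gamma$-spanner of the predecessors of $h$.

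Both hold after step 0.

*Step 1.* Lemma 10 applies by (I). If a removed vector $h$ is settled, then (2) shows that its sign is known. It also shows that, on $K$, the share $\sigma_{hh}$ is at least $1/(4m^3)$ and varies by a factor at most $e^{m^{-2}}$. With (1), this gives (II) for $h$.

If a removed vector $h$ is not settled, then $\|u_h\|_B>2m^3$ at $q$. By (I) we have $\|\cdot\|_B\le2d\|\cdot\|_{\beta(R_i,q)}$, so $h\in V_i(q)$. Hence, after step 1, the unsettled vectors have total weight at most
$$4^{-i-1}\,(d+\nu_i(q)).\tag{3}$$

*Step 2.* When this step begins, (I) and (II) give $\|u_a\|_B\le8m^4$ on $K$ for every settled $a$. We claim that after $r$ exchanges the bound is $8m^4(4d)^r$. This is at most $\Gamma$, since $r\le m$.

Assume the claim holds when $h$ is reached. The predecessors of $h$ are all settled, and they include $B$. So $B$ is known to be a $\Gamma$-spanner of them. Lemma 10 therefore applies, and Lemma 7 justifies measuring $\sigma_{hh}$. With (1), this gives (II) for $h$.

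The outgoing vector $b$ has share at least $1/d$ at one point of $K$, and hence at least $1/(2d)$ on $K$, by (1). The shares of a relation sum to at most $2$. Solving the relation for $u_b$ thus shows that its norm in the new basis is at most $4d$. So the exchange multiplies every norm by at most $4d$, and $u_h$ now has norm $1$. This proves the claim.

*Step 3.* By (II), the relations $(h,B_h)$ for $h\in R_{i+1}\setminus R_0$ form a derivation of $R_{i+1}$ at every $x\in K$. Let $B$ be the new basis and $h\in R_{i+1}\setminus B$. By Lemma 4, $x$ and $x'$ $(2^{2m^3}\varepsilon_0,3/m)$-agree on $(h,B)$. We have $\sigma_{hh}\ge1/d$ at $x'$, and therefore $\sigma_{hh}\ge1/(2d)$ at $x$. This restores (I). Since $R_L=H$, all signs are known at the end.

*Number of queries.* Every vector of $R_{i+1}$ has weight at least $4^{-i-1}$. By (3), round $i$ makes at most $d+\nu_i(q)$ insertions. By Lemma 6 there are $O(d\log m)$ insertions in all. Next we count the calls to Lemma 10 by outcome.

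- There are $O(d\log m)$ wins.
- The links form a forest on the vectors that have ever belonged to $B$. Each insertion adds one such vector, and each renewal at most $d$. So there are $O(d\log m)$ links.
- In step 2, outcome (c) occurs at most once per insertion. In step 1, it multiplies the weight of $G$ by at most $1-1/d$. It thus occurs there $O(d\log m)$ times in round $0$. By (3), in round $i+1$ the number of occurrences is at most
$$1+d\ln\frac{4(d+\nu_i(q))}{d}=O(d+\nu_i(q)).$$
By Lemma 6, these numbers sum to $O(d\log m)$.

Each call and each insertion uses $O(1)$ queries of its own, apart from wins. The depth is therefore $O(d\log m)$, and Lemma 3 extends the tree to all inputs. ∎

## 4 Lower bounds

For $k$-SUM we use the cell-counting argument of Dobkin and Lipton [DL78].

**Theorem 11.** *The linear decision tree complexity of $k$-SUM is $\Theta(nk\log(n/k))$ for $2\le k\le n/2$. That of subset-sum is $\Theta(n^2)$.*

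*Proof.* The upper bounds are in Corollary 2. The inputs reaching a leaf labeled "no" form a convex set that avoids all the hyperplanes. So there are at least as many leaves as open cells.

Fix the first $n'=\lceil3n/4\rceil$ coordinates, linearly independent over $\mathbb Q$. The negated sums of $k-1$ of them cut the line into more than $\binom{n'}{k-1}\ge(3n/(4k))^{k-1}$ intervals. Each of the other $\lfloor n/4\rfloor$ coordinates can be placed generically in any interval, and different choices give different cells. Taking logarithms gives $\Omega(nk\log(n/k))$.

This argument uses only hyperplanes with distinct indices, so taking $k=\lfloor n/2\rfloor$ covers subset-sum. ∎

**Theorem 12.** *For $n\ge1$ and $m\ge2$, the depth needed for point location, in the worst case over arrangements of $m$ hyperplanes in $\mathbb R^n$, is $\Theta(\min\{m,n\log m\})$.*

We need an arrangement in which a single cell is hard to cover by leaves.

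**Lemma 13.** *If $n$ is large and $300n\le p\le n\log n$, then some arrangement of $2p$ hyperplanes in $\mathbb R^n$ requires depth greater than $p/100$.*

*Proof.* We use two facts about a convex body $Q\subset\mathbb R^n$ with centroid $c$ and covariance matrix $\Sigma$. First, $\det\Sigma\ge(2\pi e)^{-n}\operatorname{vol}(Q)^2$, because Gaussians maximize entropy for a given covariance. Second, $Q$ contains $\{c+\Sigma^{1/2}y:|y|\le1\}$ [KLS95, Theorem 4.1].

Take independent standard Gaussian vectors $g_1,\dots,g_p$ and the hyperplanes $\langle g_i,x\rangle=\pm n^{0.6}$. With probability $1-o(1)$, all $|g_i|\le2\sqrt n$. Suppose that this holds and that there is a tree of depth $D=\lfloor p/100\rfloor$. We derive an event of probability $o(1)$.

By Hoeffding's inequality, the cell of the origin covers at least half of the cube $[-\frac12,\frac12]^n$. Some leaf for this cell therefore meets the cube in a set whose closure $Q$ is a polytope of volume at least $2^{-D-1}$. Write
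$$Q=\{x:\langle y_j,x-c\rangle\le1,\ 1\le j\le D+2n\}.$$
On $Q$ we have $\langle g_i,x-c\rangle\le2n^{0.6}$. By polarity, every $g_i$ lies in $2n^{0.6}\operatorname{conv}(0,y_1,y_2,\dots)$.

Let $r=\lfloor n/2\rfloor$, and let $s$ be the $r$th largest eigenvalue of $\Sigma$. The trace of $\Sigma$ is at most $n$, so $\det\Sigma\le e^ns^{n/2}$ if $s\le1$. The first fact gives $s=\Omega(2^{-4D/n})$, and hence $s\ge n^{-0.2}$.

Let the rows of $A$ be orthonormal eigenvectors for the $r$ largest eigenvalues. The second fact gives $y_j^T\Sigma y_j\le1$, so $|Ay_j|\le n^{0.1}$. Thus all $Ag_i$ lie in the convex hull of $0$ and $D+2n$ vectors $v_j\in\mathbb R^r$ of length at most $2n^{0.7}$.

Round the entries of $A$ and of the $v_j$ to multiples of $n^{-3}$, obtaining $\tilde A$ and $\tilde v_j$. Then $\tilde Ag_i$ is within $\ell_1$ distance $1$ of $\operatorname{conv}(0,\tilde v_1,\tilde v_2,\dots)$. Hence
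$$\tilde Ag_i\in Y:=2\operatorname{conv}(\tilde v_1,\dots,\tilde v_{D+2n},\pm e_1,\dots,\pm e_r)\quad\text{for all }i.\tag{4}$$

Now fix one possible pair $(\tilde A,Y)$. The polytope $Y$ is generated by at most $D+3n\le p/50$ points of length at most $5n^{0.7}$. It is covered by the simplices spanned by $0$ and $r$ of these points, so
$$\operatorname{vol}Y\le\binom{D+3n}{r}\frac{(5n^{0.7})^r}{r!}\le\bigl(O(n^{-0.3}\log n)\bigr)^r\le n^{-n/10}.$$
The singular values of $\tilde A$ are at least $1/2$, so $\tilde Ag_i$ has density at most $1$. For the fixed pair, (4) therefore has probability at most $n^{-np/10}$.

A pair is specified by $r(D+3n)\le np/100$ entries, each with at most $n^4$ values. So (4) holds for some pair with probability at most $n^{np/25-np/10}=o(1)$. ∎

*Proof of Theorem 12.* The upper bound follows from Theorem 1 and from querying every hyperplane. Hyperplanes orthogonal to the axes give, by counting cells, the lower bounds $\min\{m,n\}$ and $n\log(m/n)$. These suffice if $m\le600n$, if $m\ge n^2$, or if $n$ is bounded. Otherwise apply Lemma 13 with $p=\lfloor\min\{m/2,n\log n\}\rfloor$, and add arbitrary hyperplanes to reach $m$. ∎

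## 5 Query size

Algorithm 1 may use dense queries. For constant $k$ we can avoid them. We take the inference rule of [KLM19] and apply Fredman's accounting to all rounds together. The same accounting also makes the tree deterministic.

**Theorem 14.** *Let $H\subset\mathbb Z^d$ consist of $m\ge2$ nonzero vectors of $\ell_1$ norm at most $w$. Their signs can be found with $O(d\log(2w)\log m)$ queries of the forms $\pm h$ and $\pm h\pm h'$, where $h,h'\in H$. In particular, for constant $k$, both $k$-SUM and $k$-LDT have $2k$-linear decision trees of depth $O(n\log n)$.*

*Proof.* We may assume that no two vectors are opposite. By Lemma 3 we may assume that $q$ lies in an open cell of the arrangement defined by the nonzero vectors $h$ and $h\pm h'$. There are $m^{O(d)}$ such cells. A cell is *live* if it is consistent with the answers so far.

*Inference, following [KLM19].* Fix a point $x$ in a cell. For $S\subseteq H$, negate elements as needed to make them positive at $x$, and list them as $a_1,a_2,\dots$ by increasing value. Put $a_0=0$ and $\delta_j=a_j-a_{j-1}$. Say that $S$ *infers* $h$ if $h$ or $-h$ is a nonnegative combination of the $\delta_j$. The signs and order of $S$ then determine the sign of $h$. A superset of $S$ infers everything that $S$ does.

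We claim that every $S$ is inferred by a subset of size at most $r_0=O(d\log(2w))$, where we take $r_0\ge d$. Scan $S$ in increasing order, keeping an element unless those already kept infer it. Let $a_1,\dots,a_r$ be the kept elements, with differences $\delta_j$.

The subset sums of the $\delta_j$ are integer vectors of $\ell_1$ norm at most $2wr$, so they take at most $(2e(2wr/d+1))^d$ values. If $r>r_0$, this is less than $2^r$. Then $\sum_{j\le t}\alpha_j\delta_j=0$ for some $t$, with $\alpha_j\in\{0,\pm1\}$ and $\alpha_t=-1$. It follows that $a_t=\sum_{j<t}(1+\alpha_j)\delta_j$, so $a_t$ would not have been kept. This proves the claim.

*Choosing a sample.* Let $U$ be the set of vectors not yet inferred. Draw $20r_0$ independent uniform elements of $U$. The sample *fails* for a cell if it infers less than half of $U$ there. In that case, some $r_0$ of its entries infer less than half of $U$ and yet infer the other $19r_0$ entries. For a fixed cell, this has probability at most
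$$\binom{20r_0}{r_0}2^{-19r_0}\le2^{-d}.$$
So some sample fails for at most a $2^{-d}$ fraction of the live cells.

In each round we choose such a sample, query its signs, sort it by absolute value, and remove the inferred vectors from $U$. The cells that remain live all give the same inferred set. Either $U$ is halved, or the sample fails for all these cells and the number of live cells has dropped by a factor at least $2^d$. Hence there are $O(\log m)$ rounds.

*Sorting.* We sort by insertion. Each live cell predicts a position for the next element, and we test the median prediction with at most two comparisons. Either the element is placed, or at least half the live cells are eliminated and we try again. Over all rounds there are $O(r_0\log m)$ placements and $O(d\log m)$ failed tests. This proves the bound.

For $k$-SUM, take $d=n$ and $w=k$. For $k$-LDT, work as in [KLM19] with the $kn+1$ coordinates $c$ and $\alpha_jq_i$, and take $w=k+1$. In both cases a query involves at most $2k$ input numbers. ∎

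Each of these queries takes $O(k)$ arithmetic operations, so for constant $k$ both problems also have algebraic computation trees of depth $O(n\log n)$. With $w=4$, Theorem 14 sorts the sumset of two sets of $n$ reals using $O(n\log n)$ queries of size at most $8$.

## Appendix A. Proof of Lemma 4

Norms and distances in $\mathbb R^H$ are in $\ell_1$. For $S\subseteq H$, let $Z_x(S)$ be the space of vectors $\varphi$ supported on $S$ with $\sum_a\varphi_au_a=0$ at $x$. We show that a diagonal map close to the identity nearly carries $Z_x(R)$ to $Z_{x'}(R)$.

First, suppose that $B$ is a $\Gamma$-spanner of $S$ at some point $x$, that $h\notin S$, and that $\varphi$ is supported on $B\cup\{h\}$. Then
$$\operatorname{dist}(\varphi,Z_x(S))\ge\|\varphi\|/\Gamma.\tag{5}$$
Indeed, for $\psi\in Z_x(S)$ we have $\varphi_h=(\varphi-\psi)_h$ and
$$\sum_{b\in B}|\varphi_b|=\Bigl\|\sum_{a\in S}(\varphi_a-\psi_a)u_a\Bigr\|_B\le\Gamma\sum_{a\in S}|\varphi_a-\psi_a| .$$

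*Expanding in the derivation.* Let $\theta$ be the relation of an element $a$ in the derivation at $x$, and let $S$ be the set of predecessors of $a$. Then $Z_x(S\cup\{a\})=Z_x(S)\oplus\mathbb R\theta$ and $1\le\|\theta\|\le2$. Moreover $\operatorname{dist}(\theta,Z_x(S))\ge1/\Gamma$, either by (5) or because $|\theta_a|\ge1/\Gamma$.

Thus, if $\varphi=\psi+\alpha\theta$ with $\psi\in Z_x(S)$, then $|\alpha|\le\Gamma\|\varphi\|$ and $\|\psi\|\le3\Gamma\|\varphi\|$. By induction, every $\varphi\in Z_x(R)$ is a combination of the relations of the derivation, with coefficients of total absolute value at most $(4\Gamma)^{m-1}\|\varphi\|$.

*The diagonal map.* Put $\rho_a=\ln(z_a(x')/z_a(x))$. Sort these numbers, and split them into groups at every gap larger than $2\eta$. Let $\Delta$ be the diagonal matrix with $\Delta_a=e^{\rho_a-\bar\rho(a)}$, where $\bar\rho(a)$ is the least value in the group of $a$. Then $1\le\Delta_a\le e^{2m\eta}$.

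Let $\theta$ and $\theta'$ be one relation of the derivation, evaluated at $x$ and at $x'$. There is a number $r$ with $\theta'_a=e^{\rho_a-r}\theta_a$ for all $a$. Call $a$ *significant* if $\max\{|\theta_a|,|\theta_a'|\}>\varepsilon$. At least one index is significant.

By agreement, $|\rho_a-r|\le\eta$ for all significant $a$. So they lie in a single group, with least value $\bar\rho$. Put $\kappa=e^{r-\bar\rho}\le e^{(2m+1)\eta}\le2$. Then $\Delta_a\theta_a=\kappa\theta'_a$ for significant $a$. For any other $a$, these two numbers have the same sign and absolute value at most $2\varepsilon$. Hence
$$\|\Delta\theta-\kappa\theta'\|\le2m\varepsilon .$$
Combining this with the expansion above gives
$$\operatorname{dist}(\Delta\varphi,Z_{x'}(R))\le2m(4\Gamma)^{m-1}\varepsilon\|\varphi\|\qquad\text{for all }\varphi\in Z_x(R).\tag{6}$$

*Conclusion.* Now let $\theta$ and $\theta'$ be the relation $(h,B)$ at $x$ and at $x'$. Put $\varepsilon'=2^{2m^3}\varepsilon\le1$. We have $Z_{x'}(R)=Z_{x'}(R\setminus\{h\})\oplus\mathbb R\theta'$. By (6), there is an $\alpha$ such that $\Delta\theta-\alpha\theta'$ is within $4m(4\Gamma)^{m-1}\varepsilon$ of $Z_{x'}(R\setminus\{h\})$. This vector is supported on $B\cup\{h\}$, so (5) at $x'$ gives
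$$\|\Delta\theta-\alpha\theta'\|\le m(4\Gamma)^m\varepsilon\le\eta\varepsilon' .$$
The restrictions of $\theta$ and $\theta'$ to $B$ have norm $1$, so $1-\eta\le|\alpha|\le e^{2m\eta}+\eta$.

Suppose that $\max\{|\theta_a|,|\theta'_a|\}>\varepsilon'$. The numbers $\Delta_a|\theta_a|$ and $|\alpha\theta'_a|$ differ by at most $\eta\varepsilon'$, and the larger is at least $(1-\eta)\varepsilon'$. They are therefore within a factor $e^{2\eta}$. It follows that $|\theta_a|$ and $|\theta_a'|$ are within a factor $e^{(2m+4)\eta}\le e^{3m\eta}$. ∎

## Appendix B. Proof of Lemma 6

Put $L=\lceil\log m\rceil+1$. Fix a basis $B_0\subseteq H$ and give its elements level $0$. Give the other vectors independent levels with law $p$, where $p(\{0,\dots,i\})=2^{i-L}$. Then $R_0=B_0$ with probability at least $1/2$. We compare $p$ with the law $p'$, defined as the average of $p$ and the point mass at $L$.

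*Configurations.* A *configuration* is a sequence $\gamma=(A_i,W_i)_{i<L}$ of pairs consisting of a basis and a subset of $H$. It is *present* for $\lambda$ if some $x\in X$ has $\beta(R_i,x)=A_i$ and $V_i(x)=W_i$ for all $i<L$. We consider only configurations that are present for some $\lambda$.

For every $\lambda$, only $m^{O(d)}$ configurations are present. Indeed, Lemma 5 counts the tuples of bases. Given the bases and the signs of $H$ at $x$, the sets $V_i(x)$ are determined by the signs of $mL$ linear forms.

Fix $\gamma$. Let $E=\bigcup_iA_i$, so that $|E|\le dL$. Let $\mu(h)=1+\max\{i:h\in W_i\}$, with $\mu(h)=0$ if there is no such $i$. We use two observations.

- If $\gamma$ is present, then $\lambda(h)\ge\mu(h)$ for all $h$, because $V_i(x)\cap R_i=\emptyset$. In particular, $\mu=0$ on $B_0$.
- If $\gamma$ is present, it stays present when we raise the level of a vector outside $E\cup B_0$. This follows from property 1 of Lemma 5.

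Define
$$\Phi_\gamma(\lambda)=\mathbf 1[\gamma\text{ is present}]\prod_{h:\,\mu(h)\ge1}\bigl(1+4^{\mu(h)-\lambda(h)-1}\bigr).$$

*Change of measure.* By the first observation, $\mathbb E_p\Phi_\gamma$ is the integral of $\mathbf 1[\gamma\text{ is present}]$ against a product of measures $\pi_h$, $h\notin B_0$. If $\mu(h)=0$, then $\pi_h=p$. Otherwise $\pi_h(i)=p(i)(1+4^{\mu(h)-i-1})$ for $i\ge\mu(h)$, and $\pi_h(i)=0$ for smaller $i$.

We have $p(i)=2^{i-1-L}$ for $i\ge1$. So for $1\le\mu(h)\le j\le L$,
$$\sum_{i\ge j}\pi_h(i)\le1-2^{j-1-L}+\sum_{i\ge j}2^{i-1-L}4^{j-i-1}\le1-2^{j-2-L}=\sum_{i\ge j}p'(i).$$
The inequality between the two outer sums extends to $j<\mu(h)$, since $\pi_h$ vanishes there. It also holds when $\mu(h)=0$. Thus replacing $\pi_h$ by $p'$ cannot decrease the integral of a nonnegative nondecreasing function.

By the second observation, we may make this replacement for every $h\notin E$, one at a time. For $h\in E$ we use the pointwise bound $\pi_h\le\frac52p'$. Summing over all configurations gives
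$$\mathbb E_p\sum_\gamma\Phi_\gamma\le(5/2)^{dL}\,\mathbb E_{p'}\bigl[\text{number of present configurations}\bigr]=m^{O(d)} .$$

*Choice of levels.* Conditioning on $R_0=B_0$ at most doubles this expectation. So some $\lambda$ with $R_0=B_0$ has $\Phi_\gamma(\lambda)\le m^{O(d)}$ for every $\gamma$. Take any $x\in X$, and let $\gamma$ be its configuration. Since $\ln(1+s/4)\ge s/5$ for $0\le s\le1$,
$$\sum_{i<L}\nu_i(x)\le\frac43\sum_{h:\,\mu(h)\ge1}4^{\mu(h)-\lambda(h)}\le\frac{20}3\ln\Phi_\gamma(\lambda)=O(d\log m).\qquad∎$$
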